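\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{Twistor functions and the ergodicity of frame flows with special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the frame flow of a closed negatively curved manifold with special
holonomy is ergodic, and in fact Bernoulli, on the holonomy bundle. In particular
the unitary frame flow of every closed negatively curved K\"ahler manifold is
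ergodic, with no restriction on the dimension or the pinching. We deduce that
Brin's conjecture on frame flows holds in a $C^2$ neighbourhood of every such
K\"ahler metric. The proof turns a first integral into a twistor function by
applying commuting Lax operators until the process terminates. The same argument
shows that Killing tensors of every rank are parallel on compact Calabi--Yau
manifolds, on compact K\"ahler manifolds of general type, and on compact
quaternion-K\"ahler manifolds of negative scalar curvature.
\end{abstract}

\section{Introduction}

The simplest first integrals of a geodesic flow come from isometries. Integrals of
higher degree in the velocities are known as hidden symmetries, and it is usually
hard to decide whether a given metric has any. An old problem in ergodic theory
turns on a question of this kind.

Let $M$ be a closed $n$-manifold of negative sectional curvature. The {\em frame
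flow} moves an orthonormal frame by parallel transport along the geodesic tangent
to its first vector. An orbit cannot leave the {\em holonomy bundle}, the set of
frames reached from the initial one by parallel transport along arbitrary curves.
The problem is whether this is the only obstruction to ergodicity.

Brin \cite{B82} conjectured that the flow on oriented frames is ergodic whenever
the holonomy group is $SO(n)$. This is known for an open dense set of metrics
\cite{B75}, for odd $n\neq7$ \cite{BG80}, and under pinching assumptions in the
other dimensions \cite{BK84,BP03,CLMS1}.

For smaller holonomy the main case is that of a K\"ahler manifold of complex
dimension $m$, where the holonomy bundle consists of the unitary frames. There are
examples in every dimension $m\geq 2$ which are not even homotopy equivalent to
locally symmetric spaces \cite{ST22}. Brin and Gromov \cite{BG80} proved that the
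unitary frame flow is ergodic if $m$ is odd or $m=2$. The strongest later result
known to us is due to Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS2}. It
covers even $m\geq6$, $m\neq28$, provided that the holomorphic sectional curvature
is $\lambda(m)$-pinched, where $\lambda(m)>11/12$. In this paper we remove all
these restrictions.

Our model is Kolokoltsov's proof \cite{K83} that a surface of genus at least two
has no polynomial integrals other than functions of the energy. Expand an integral
in the angle $\theta$ on the unit tangent circles,
\[
\phi=\sum_{|k|\leq w}\phi_k,\qquad \phi_k\propto e^{ik\theta}.
\]
The geodesic vector field is the sum of two operators which raise and lower $k$ by
one, and the raising operator is a Cauchy--Riemann operator \cite{GK80}. It
annihilates $\phi_w$. So $\phi_w$ is a holomorphic section of the $w$th power of
the tangent bundle, and it vanishes if $w>0$.

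In higher dimensions the top coefficient is no longer holomorphic. Only its {\em
symmetrised} $\bar\partial$-derivative vanishes. We overcome this with an idea
from the work of Dunajski and Mason \cite{DM03}, who study hidden symmetries of
the hyper-K\"ahler equations by means of global functions on twistor space. In
their Proposition 4.1 a symmetry of the hierarchy gives a Killing spinor with one
unprimed index, and one further derivative gives a twistor function. We shall see
that a twistor function can be extracted in this way from a symmetry of any valence.

The proof of ergodicity has three steps:
\begin{itemize}
\item[{\bf (1)}] show that an eigenfunction of the flow is polynomial in the frame,
\item[{\bf (2)}] differentiate its top coefficient until a twistor function appears,
\item[{\bf (3)}] use negative curvature to show that this function has weight zero.
\end{itemize}
Step {\bf (1)} rests on a theorem of Guillarmou, Paternain, Salo and Uhlmann
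\cite{GPSU}. Its use for frame flows is due to \cite{CLMS1,CLMS2}, and we review it
in \S\ref{review}. Those papers bound the degree of the polynomial by the Pestov
identity, which is where they need pinching. We replace that argument by {\bf (2)}
and {\bf (3)}.

Step {\bf (2)} is taken in \S\ref{twistor} and step {\bf (3)} in \S\ref{vanishing}.
Neither needs a sign for the sectional curvature, and together they give a vanishing
theorem for Killing tensors (Corollary \ref{killing}). Such theorems were known for
vector fields when the Ricci curvature is non-positive \cite{Bo46}, and in all ranks
when the sectional curvature is non-positive \cite{DS11,HMS16}. The second hypothesis
fails for every non-flat Calabi--Yau metric.

In \S\ref{special} we prove the main result, Theorem \ref{main}: {\em if the
restricted holonomy group is not $SO(n)$, then the frame flow is Bernoulli on the
holonomy bundle.} In \S\ref{near} we prove Brin's conjecture for all metrics close
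to a negatively curved K\"ahler metric (Theorem \ref{local}). We do not prove it for
arbitrary metrics of holonomy $SO(n)$. The curvature identities that we use are
collected in the appendix.

\section{Frame flows and hidden symmetries}\label{review}

Let $M$ be a closed connected smooth Riemannian $n$-manifold. Let $G\subset SO(n)$
be a closed subgroup, and let $P$ be a principal $G$-bundle of orthonormal frames
$u:\R^n\to T_xM$ which is preserved by parallel transport.

For $\xi\in\R^n$ let $B(\xi)$ be the horizontal vector field on $P$ whose value at
$u$ projects to $u\xi$. For $A\in\mathfrak g$ let $A^*$ be the vertical field
generated by $A$. Both are extended complex linearly, and they satisfy
\begin{equation}\label{structure}
[A^*,B(\xi)]=B(A\xi),\qquad [B(\xi),B(\eta)]=-R(\xi,\eta)^*,
\end{equation}
where $R(\xi,\eta):P\to\mathfrak g_\C$ is the curvature. The frame flow is
generated by $B(e_1)$. We give $P$ the product of the Riemannian and Haar measures.
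The real fields $B(\xi)$ preserve this measure, so the formal adjoint of $B(\xi)$
is $-B(\bar\xi)$.

The group acts on functions by $(g\phi)(u)=\phi(ug)$, and
\begin{equation}\label{equivariance}
B(g\xi)(g\phi)=g\big(B(\xi)\phi\big).
\end{equation}
A smooth complex function is {\em $G$-finite} if its translates span a
finite-dimensional space. The operators $B(\xi)$ and $A^*$ preserve this property.

\begin{defi}
A hidden symmetry along $\nu\in\C^n$ is a $G$-finite function $\phi$ on $P$ such
that $B(\nu)\phi=c\phi$ for some constant $c$. It is trivial if $B(\xi)\phi=0$ for
all $\xi$.
\end{defi}

To relate this to the usual notion, let $\cV$ be a Hermitian bundle over $M$ with a
unitary connection. Regard a section $f$ of $S^kT^*M\otimes\cV$ as a $\cV$-valued
polynomial $f(v)$ on the tangent spaces. It is a {\em Killing tensor} if
$(\nabla_vf)(v)=0$ for all $v$. For $n\geq3$, it is a {\em conformal Killing tensor}
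of degree $k$ if it is trace-free and $(\nabla_vf)(v)=0$ for all complex null vectors
$v$.

Suppose that $\cV=P\times_GV$ for a unitary representation $V$, and put
\[
f_\nu(u)=u^{-1}f(u\nu)\in V .
\]
The components of $f_\nu$ are $G$-finite, and
$B(\nu)f_\nu=u^{-1}(\nabla_{u\nu}f)(u\nu)$. Thus a Killing tensor gives hidden
symmetries along every $\nu$, and a conformal Killing tensor gives hidden symmetries
along every null $\nu$.

Now pull $\cV$ back to the unit tangent bundle $SM$, and let $X$ be the covariant
derivative along the geodesic flow. A section over $SM$ has {\em finite degree} if
its expansion in spherical harmonics on the fibres is finite. The operator $X$
changes the degree by $\pm1$. Hence, if $Xf=i\lambda f$ and $f$ has finite degree,
the top component of $f$ is a conformal Killing tensor. We need the following known
results.

\begin{prop}\label{analysis}
Let $M$ have sectional curvature at most $-\delta<0$, and let $\lambda\in\R$.
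\begin{enumerate}
\item[(i)] Every $L^2$ solution of $Xf=i\lambda f$ is smooth.
\item[(ii)] {\em\cite[\S4]{GPSU}} Every smooth solution has finite degree.
\item[(iii)] {\em\cite[\S4]{GPSU}} There are no non-zero $\cV$-valued conformal
Killing tensors of degree $k\geq k_0$. Here $k_0$ depends only on $n$, $\delta$, the
rank of $\cV$ and a bound for the curvature of $\cV$.
\end{enumerate}
\end{prop}

Part (ii) is the finite degree theorem of \cite{GPSU} for the skew-Hermitian Higgs
field $-i\lambda$.

Part (i) is a standard consequence of the spectral theory of Anosov flows (see
\cite{L23}), and we recall the reason. The orthogonal projection onto the $L^2$
eigenspace is the strong limit, as $s\downarrow0$, of each of the two operators
$s\,(s\pm(X-i\lambda))^{-1}$. The two resolvents continue meromorphically as maps
from smooth sections to distributions, with polar parts of finite rank. The ranges
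of the polar parts have wave front sets in $E_u^*$ for one sign and in $E_s^*$ for
the other \cite{DZ16,DG16}. Since $E_u^*\cap E_s^*=0$, the projection maps smooth
sections into a finite-dimensional space of smooth sections. This image is dense in
the eigenspace, so it is the whole eigenspace.

\section{Twistor functions}\label{twistor}

In this section and the next we consider two geometries.
\begin{itemize}
\item $M$ is K\"ahler, $n=2m$ and $G=U(m)$. The {\em admissible} complex structures
on $\R^n$ are the standard one and its negative.
\item $M$ is quaternion-K\"ahler, $n=4m$ and $G=Sp(m)Sp(1)$. If $m=1$ we take this
to mean anti-self-dual and Einstein. The admissible complex structures are those in
$\mathfrak{sp}(1)$, and they form a two-sphere.
\end{itemize}
The holonomy group is allowed to be smaller than $G$.

\subsection{The Lax operators}

Fix an admissible $J\in\mathfrak g$, and let $L\subset\C^n$ be its
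$(-i)$-eigenspace. The centraliser $Z$ of $J$ in $G$ is $U(m)$ or $Sp(m)U(1)$. It is
connected and acts irreducibly on $L$.

A function has {\em weight} $w$ if it is an eigenfunction of $iJ^*$ with eigenvalue
$w$. Every $G$-finite function is a finite sum $\phi=\sum\phi_w$ of functions of
integer weight. By (\ref{structure}), $B(\xi)$ raises weights by one if $\xi\in L$,
and lowers them by one if $\xi\in\bar L$.

In the K\"ahler case let $\cF$ be the space of all $G$-finite functions. In the
quaternionic case choose $0\neq E\in\mathfrak{sp}(1)_\C$ with $[iJ,E]=2E$, and let
$\cF$ be the space of $G$-finite functions annihilated by $E^*$. In both cases $\cF$
is invariant under $Z$.

\begin{lemma}\label{lax}
The operators $B(\xi)$, $\xi\in L$, preserve $\cF$ and commute on it.
\end{lemma}
\Proof Let $\xi,\eta\in L$. In the K\"ahler case $R(\xi,\eta)=0$. In the quaternionic
case $EL=0$, so $E^*$ commutes with $B(\xi)$. Moreover $R(\xi,\eta)$ is at each point
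a multiple of $E$, by (\ref{curv1}). Now apply (\ref{structure}). \qed

\begin{defi}
A twistor function of weight $w$ is an element of $\cF$ of weight $w$ which is
annihilated by $B(\xi)$ for all $\xi\in L$.
\end{defi}

In the K\"ahler case these are the components of holomorphic tensor fields. In the
quaternionic case the $B(\xi)$ are the Lax operators $\pi^{A'}\nabla_{AA'}$. The
$Sp(m)$-invariant twistor functions are then the holomorphic sections of $\OO(w)$ on
twistor space \cite{Sa82}, which are the Killing spinors of valence $(0,w)$ in
\cite{DM03}. The other twistor functions carry additional unprimed indices.

\subsection{Termination of the chain}

The next result shows that a function annihilated by one Lax operator gives rise to
a function annihilated by all of them.

\begin{prop}\label{chain}
Let $0\neq\psi\in\cF$ have weight $w$, and suppose that $B(\ve)\psi=0$ for some
non-zero $\ve\in L$. Let $U_0$ be the span of the $Z$-translates of $\psi$, and put
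\[
U_{j+1}={\rm span}\{B(\xi)\chi:\ \xi\in L,\ \chi\in U_j\}.
\]
Then $U_d=0$, where $d=\dim U_0$. The last non-zero space $U_N$ consists of twistor
functions of weight $w+N$.
\end{prop}
\Proof By (\ref{equivariance}), $B(g\ve)$ annihilates $g\psi$ for every $g\in Z$.
Suppose that $g_1\psi,\dots,g_d\psi$ is a basis of $U_0$. The factors of
\begin{equation}\label{product}
B(g_1\ve)\,B(g_2\ve)\cdots B(g_d\ve)
\end{equation}
commute on $\cF$, and each basis vector is annihilated by one of them. So
(\ref{product}) annihilates $U_0$.

The tuples $(g_1,\dots,g_d)$ which give a basis are those where a certain determinant
is non-zero. This determinant is a real-analytic function on the connected manifold
$Z^d$, and it does not vanish identically. Such tuples are therefore dense, and by
continuity (\ref{product}) annihilates $U_0$ for all $g_1,\dots,g_d\in Z$.

The vectors $g\ve$ span $L$, so multilinearity gives $U_d=0$. The last statement
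follows from Lemma \ref{lax}. \qed

\subsection{Example: one unprimed index}

On a hyper-K\"ahler four-manifold write $L_A=\pi^{A'}\nabla_{AA'}$. Let $K_A$ be a
homogeneous polynomial in $\pi^{A'}$ which satisfies $L_{(A}K_{B)}=0$. Taking
$\psi=K_0$, we find that $U_0$ is spanned by $K_0$ and $K_1$, and $U_1$ is spanned by
$\chi=L^AK_A$. Proposition \ref{chain} says that $L_A\chi=0$. This is the passage
from a Killing spinor to a twistor function in \cite[Proposition 4.1]{DM03}.

\section{Compact manifolds without hidden symmetries}\label{vanishing}

Call $\nu\in\C^n$ {\em generic} if it is non-zero and, in the K\"ahler case, lies in
neither $L$ nor $\bar L$. Every non-zero real vector is generic.

\begin{theo}\label{nohidden}
Let $M$ be compact, and suppose that it is one of the following:
\begin{enumerate}
\item[(a)] a complex manifold of general type with an arbitrary K\"ahler metric,
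\item[(b)] a quaternion-K\"ahler manifold of negative scalar curvature,
\item[(c)] a Ricci-flat K\"ahler manifold.
\end{enumerate}
Then every hidden symmetry along a generic vector is trivial.
\end{theo}

We first deal with twistor functions. For these the result is a vanishing theorem of
Bochner type; compare \cite{Ko80,SW02}.

\begin{lemma}\label{bochner}
In cases (a) and (b) every twistor function of positive weight is zero. In case (c)
every twistor function is annihilated by all the horizontal fields.
\end{lemma}
\Proof Suppose first that $M$ is Einstein. Let $\ve_a$ be a unitary basis of $L$ and
let $\chi$ be a twistor function of weight $w$. Integration by parts and
(\ref{curv2}) give
\begin{equation}\label{identity}
\sum_a\|B(\bar\ve_a)\chi\|^2
=-\sum_a\big\langle[B(\ve_a),B(\bar\ve_a)]\chi,\chi\big\rangle
=\kappa\,w\,\|\chi\|^2,
\end{equation}
where $\kappa$ is a positive multiple of the scalar curvature. This settles (b)
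and (c).

In case (a) give $M$ the complex structure defined by $J$. This is the original one
or its conjugate, so it is of general type. Let $T$ be the holomorphic tangent bundle.

The $G$-translates of $\chi$ span a finite-dimensional space $U$ of twistor functions
of weight $w$. Evaluation gives an equivariant map $P\to U^*$, that is, a section $s$
of the associated bundle, and $\nabla^{0,1}s=0$. Every irreducible summand of this
bundle is a parallel summand of some
\[
T^{\otimes p}\otimes(T^*)^{\otimes q},\qquad p-q=w .
\]
It is therefore enough to show that these bundles have no holomorphic sections when
$p>q$. This statement does not involve the metric.

If the canonical bundle is ample, apply (\ref{identity}) to the K\"ahler--Einstein
metric of Aubin and Yau. This is Kobayashi's argument \cite{Ko80}, and it is the only
case needed in \S\ref{special} and \S\ref{near}.

In general $M$ is projective and has a canonical model $Y$ \cite{BCHM}. The complement
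of a subset of codimension at least two in $Y$ is isomorphic to an open subset of $M$.
So a holomorphic tensor on $M$ defines a section of the corresponding reflexive tensor
sheaf on $Y$. The tangent sheaf of $Y$ is semistable with respect to the ample
canonical class \cite{Gu16}, and its slope is negative. The tensor sheaf is then
semistable of negative slope, and it has no non-zero sections. \qed

\noindent{\bf Proof of Theorem \ref{nohidden}.}
Let $\phi\neq0$ satisfy $B(\nu)\phi=c\phi$. We first choose an admissible $J$ so that:
\begin{itemize}
\item the largest weight $w$ in $\phi$ is non-negative, and $\phi_w\in\cF$;
\item if $w=0$, then $\phi$ has weight zero and lies in $\cF$ for both $J$ and $-J$;
\item $\nu=\ve+\ve'$ with $0\neq\ve\in L$ and $0\neq\ve'\in\bar L$.
\end{itemize}
In the K\"ahler case, changing the sign of $J$ changes the sign of all weights. We
take the sign for which the largest weight is greatest.

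In the quaternionic case let $W$ be the $Sp(1)$-module generated by $\phi$. Let
$w\geq0$ be the largest weight in $W$, which does not depend on $J$, and let $p_J$ be
the projection of $W$ onto weight $w$. If $p_J\phi$ vanished for every $J$, then
$p_J(g\phi)$ would vanish for every $g\in Sp(1)$, which is impossible. Since $p_J\phi$
is polynomial in $J$, it is non-zero for a dense set of $J$. Also $\nu$ is an
eigenvector of at most one pair $\pm J$, because the difference of two distinct
admissible structures is invertible. We can therefore choose $J$ so that
$\phi_w=p_J\phi\neq0$ and $\ve,\ve'\neq0$. The weight $w+2$ does not occur in $W$, so
$E^*\phi_w=0$. If $w=0$, then $\phi$ is $Sp(1)$-invariant. This gives the three
properties.

The component of weight $w+1$ in the equation $B(\nu)\phi=c\phi$ is
\[
B(\ve)\phi_w=0 .
\]
Apply Proposition \ref{chain} to $\psi=\phi_w$. We obtain a non-zero space $U_N$ of
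twistor functions of weight $w+N$.

In cases (a) and (b), Lemma \ref{bochner} forces $w=N=0$. Thus $\phi=\phi_0$, and
$B(\xi)\phi=0$ for all $\xi\in L$. The same argument now applies with $-J$ in place
of $J$, and gives $B(\xi)\phi=0$ for all $\xi\in\bar L$. So $\phi$ is trivial.

In case (c), every $\chi\in U_N$ is annihilated by all the horizontal fields. If
$N\geq1$, write $\chi=\sum_j B(\xi_j)\chi_j$ with $\chi_j\in U_{N-1}$. Then
\[
\|\chi\|^2=-\sum_j\langle\chi_j,B(\bar\xi_j)\chi\rangle=0,
\]
a contradiction. Hence $N=0$, and $\phi_w$ is annihilated by all the horizontal
fields. Pairing the equation with $\phi_w$ gives
\[
c\|\phi_w\|^2=-\langle\phi,B(\bar\nu)\phi_w\rangle=0,
\]
so $c=0$. Therefore $\phi-\phi_w$ is a hidden symmetry with fewer non-zero weight
components. Induction on their number completes the proof. \qed

\begin{coro}\label{killing}
Let $M$ be as in Theorem \ref{nohidden}, and let $\cV$ be associated to a
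finite-dimensional representation of $G$. Then every $\cV$-valued Killing tensor is
parallel. If $n\geq4$, every $\cV$-valued conformal Killing tensor is parallel.
\end{coro}
\Proof Let $f$ be a Killing tensor. By the theorem, $f_\nu$ is annihilated by the
horizontal fields for every real $\nu\neq0$. Hence $\nabla f=0$.

For $n\geq4$ the generic vectors are dense in the complex null cone. So if $f$ is a
conformal Killing tensor, each trace-free polynomial $\nabla_\xi f$ vanishes on the
null cone, and is therefore zero. \qed

\noindent{\bf Remarks}
\begin{itemize}
\item Suppose in addition that the holonomy group is transitive on the unit sphere,
as it is for a Ricci-flat K3 surface or for holonomy $SU(m)$ or $Sp(m)$. Then every
polynomial integral of the geodesic flow is a polynomial in the energy. Moreover every
scalar differential operator which commutes with the Laplacian is a polynomial in the
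Laplacian. Indeed its principal symbol is a Killing tensor, so we can subtract a
multiple of a power of the Laplacian and lower the order.
\item The sign conditions are needed, since complex and quaternionic projective spaces
have non-parallel Killing vectors. In (c) one cannot assume only that $c_1=0$, as the
Liouville metrics on the two-torus show.
\end{itemize}

\section{Frame flows with special holonomy}\label{special}

\begin{theo}\label{main}
Let $M$ be a closed connected Riemannian $n$-manifold of negative sectional curvature
whose restricted holonomy group is not $SO(n)$. Then the frame flow on the holonomy
bundle is Bernoulli, and hence mixing and ergodic. In particular this holds for the
unitary frame flow of every closed K\"ahler manifold of negative sectional curvature
and complex dimension $m\geq2$.
\end{theo}
\Proof The universal cover is irreducible and is not Ricci-flat. If it is symmetric,
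it has rank one. By Berger's classification \cite[Chapter 10]{Besse}, the restricted
holonomy group $G$ is therefore $U(m)$ or $Sp(m)Sp(1)$ with $m\geq2$, or else
$G=Spin(9)$ and $M$ is covered by the Cayley hyperbolic plane.

Each of these groups has finite index in its normaliser in $O(n)$. Replacing $M$ by a
finite cover, we may assume that the full holonomy group is $G$. This changes neither
the holonomy bundle $P$ nor the flow on it. The group $G$ is transitive on the unit
sphere. So $P\to SM$ is a principal bundle for the stabiliser $K\subset G$ of $e_1$,
and the action of $K$ commutes with the flow.

We claim that the flow is weakly mixing. If $G=Spin(9)$, it is the action of a
non-compact one-parameter subgroup on a compact quotient of $F_4^{-20}$, and the claim
is Moore's theorem \cite{Mo66}.

In the other two cases the Ricci curvature is negative. So $M$ is either K\"ahler with
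ample canonical bundle or quaternion-K\"ahler with negative scalar curvature, and
Theorem \ref{nohidden} applies. Let $\lambda\in\R$ and consider
\[
\{\phi\in L^2(P):\ B(e_1)\phi=i\lambda\phi\}.
\]
This is a unitary representation of $K$, so it is a Hilbert sum of finite-dimensional
irreducible subspaces. Let $U$ be one of them. By Frobenius reciprocity $U^*$ embeds
in the restriction to $K$ of a finite-dimensional unitary representation $V$ of $G$.
A basis of $U$ then defines a $K$-equivariant $L^2$ map
\[
f:P\longrightarrow U^*\subset V .
\]
This is a section over $SM$ of the pull-back of $\cV=P\times_GV$, and it satisfies
$Xf=i\lambda f$.

By Proposition \ref{analysis}, $f$ is smooth and of finite degree. As a function on
$P$ it is thus a finite sum of terms $h_{e_1}$, where each $h$ is a section of some
$S^kT^*M\otimes\cV$. Its components are therefore $G$-finite. These components span
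$U$, so $U$ consists of hidden symmetries along $e_1$.

By Theorem \ref{nohidden} they are constant along all horizontal curves. Any two
points of the holonomy bundle are joined by such a curve. Hence $U$ consists of
constants, and the claim follows.

Finally, the time-$t$ map of the geodesic flow is Bernoulli for each $t\neq0$
\cite{Ra74}. The time-$t$ map of the frame flow is a weakly mixing extension of it by
the compact group $K$. By Rudolph's theorem \cite{Ru78}, such an extension is
Bernoulli. \qed

Thus, for special holonomy, the ergodic components of the flow on the full frame
bundle are exactly the holonomy bundles.

\section{Metrics close to a K\"ahler metric}\label{near}

A perturbation of a K\"ahler metric will usually have holonomy $SO(n)$. We now show
that every small perturbation with this holonomy has an ergodic frame flow.

\begin{theo}\label{local}
Let $g_0$ be a K\"ahler metric of negative sectional curvature on a closed connected
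manifold of real dimension $n=2m\geq4$. For every smooth Riemannian metric $g$
sufficiently close to $g_0$ in the $C^2$ topology, the frame flow of $g$ is Bernoulli
on the holonomy bundle of $g$. In particular, the flow on oriented frames is ergodic
if and only if the holonomy group of $g$ is $SO(n)$.
\end{theo}

Let $g_j\to g_0$ in $C^2$, and let $F_j$ be the oriented orthonormal frame bundle of
$g_j$. We identify $F_j$ with $F_0$ by the positive $g_0$-symmetric endomorphism which
takes $g_0$-frames to $g_j$-frames. This identifies the associated bundles too. For
large $j$ the curvatures are uniformly bounded and uniformly negative. So for a fixed
representation $V$ of $SO(n)$, the constant $k_0$ in Proposition \ref{analysis} can be
chosen independently of $j$.

\begin{lemma}\label{compact}
Fix $V$ and $k$. Let $f_j$ be $\cV$-valued sections of unit $L^2$ norm. Suppose that
either each $f_j$ has degree at most $k$ and is invariant under the geodesic flow of
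$g_j$, or each $f_j$ is a conformal Killing tensor of degree $k$ for $g_j$. Then a
subsequence converges in $L^2$ to a smooth solution of the same equation for $g_0$.
\end{lemma}
\Proof In each case we have first order equations $D_jf_j=0$ on a fixed bundle of
finite rank over $M$, and the coefficients of $D_j$ converge uniformly to those of
$D_0$. The symbol of $D_0$ at a real covector $\zeta\neq0$ is multiplication by
$\zeta(v)$, acting on polynomials restricted to the unit sphere or to the null cone.
It is injective. Hence
\[
\|f_j\|_{H^1}\leq C\big(\|(D_0-D_j)f_j\|_{L^2}+1\big)\leq o(1)\|f_j\|_{H^1}+C .
\]
The result follows from Rellich's lemma and elliptic regularity. \qed

\begin{lemma}\label{line}
Suppose that the frame flows on the $F_j$, $j\geq1$, are not ergodic. Then, for
infinitely many $j$, there is a smooth field of lines $\ell(v)\subset v^\perp$ over the
unit tangent bundle of $g_j$ which is parallel along geodesics.
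\end{lemma}
\Proof Put $K=SO(n-1)$, which is a simple group because $n-1$ is odd and at least
three. Decompose the invariant $L^2$ functions on $F_j$ under $K$, as in the proof of
Theorem \ref{main}. The geodesic flow is ergodic, so some non-trivial irreducible
representation occurs. By Proposition \ref{analysis}(i) we obtain a non-zero, smooth,
equivariant and flow-invariant map from $F_j$ to such a representation.

Any continuous $K$-invariant function of this map descends to an invariant function on
the unit tangent bundle, and so is constant. The map therefore takes values in a single
orbit $K/H_j$, where $H_j$ is a proper closed subgroup. Pass to a subsequence along
which $H_j$ converges in the Hausdorff metric to a closed subgroup $H$.

We first show that $H\neq K$. Otherwise $\mathfrak k$ is irreducible under $H_j$ for
large $j$, since invariant subspaces would subconverge to a $K$-invariant one. The Lie
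algebra of $H_j$ is then zero, so $H_j$ is finite. By Jordan's theorem there is an
integer $r\geq1$ such that $r$th powers commute in every finite subgroup of $K$. In the
limit they commute in $K$. This is impossible, because every element of $K$ is an $r$th
power.

By the theorem of Montgomery and Zippin \cite{MZ42}, $H_j$ is conjugate to a subgroup of
$H$ for large $j$. We thus have smooth, equivariant, flow-invariant maps
\[
f_j:F_j\longrightarrow K/H .
\]
Realise $K/H$ as a $K$-orbit in a representation $V$ of $SO(n)$. By Proposition
\ref{analysis}, the $f_j$ have uniformly bounded degree. By Lemma \ref{compact} they
subconverge to a map $f_0:F_0\to K/H$ of the same kind. Theorem \ref{main} shows that
$f_0$ is constant on the unitary frames. By equivariance its value there is fixed by
$U(m-1)$. After a conjugation we may therefore assume that $U(m-1)\subset H$.

As a real representation of $U(m-1)$,
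\[
\mathfrak{so}(2m-1)=\mathfrak u(m-1)\oplus\Lambda^2\C^{m-1}\oplus\C^{m-1}.
\]
The last two summands are irreducible and inequivalent, except that the middle one is
zero when $m=2$. The last summand generates the whole Lie algebra. So the Lie algebra of
$H$ is $\mathfrak u(m-1)$ or $\mathfrak{so}(2m-2)$.

In both cases the vectors in $e_1^\perp$ fixed by the identity component of $H$ form a
line, and $H$ preserves this line. The maps $f_j$ now give the required line fields.
\qed

\noindent{\bf Proof of Theorem \ref{local}.}
Suppose that $g_j\to g_0$, that each $g_j$ has holonomy $SO(n)$, and that none of the
frame flows on $F_j$ is ergodic. Pass to the subsequence in Lemma \ref{line}. Let
$\Pi_j(v)\in S^2TM$ be the orthogonal projection onto $\ell(v)$. It is flow-invariant,
and hence of finite degree.

We claim that for large $j$ the metric $g_j$ has no non-zero $S^2TM$-valued conformal
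Killing tensors of degree $k\notin\{0,2\}$. By Proposition \ref{analysis}(iii) only
finitely many $k$ need be considered. If the claim failed for one of them, Lemma
\ref{compact} would give a non-zero tensor of that degree for $g_0$. By Corollary
\ref{killing} it would be parallel. It would thus define a $U(m)$-equivariant spherical
harmonic of degree $k$ with values in $S^2\C^n$.

An equivariant function on the sphere is determined by its value at $e_1$, which is fixed
by $U(m-1)$. It is therefore a linear combination of the identity and
\[
v\otimes v,\qquad Jv\otimes Jv,\qquad v\otimes Jv+Jv\otimes v .
\]
These contain harmonics of degrees $0$ and $2$ only, which proves the claim.

The even and odd parts of $\Pi_j$ are separately flow-invariant. Applying the claim to
their top components, we see that the odd part vanishes and the even part has degree at
most two. So on each tangent space $\Pi_j$ extends to a symmetric matrix of real
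homogeneous quadratic polynomials. This matrix has rank one and trace $|v|^2$, and it
satisfies $\Pi_j(v)v=0$.

By unique factorisation, $\Pi_j=b\;a\otimes a$ for a homogeneous polynomial $b$ and a
homogeneous vector-valued polynomial $a$. Since $a(v)\perp v$, the vector $a$ is not
constant. So $a$ is linear and $b$ is a positive constant, and
\[
\Pi_j(v)=Iv\otimes Iv,\qquad |Iv|=|v|,\qquad Iv\perp v
\]
for a linear map $I$. Thus $I$ is an orthogonal complex structure. It is unique up to
sign, and it defines a smooth tensor field on the universal cover.

The line spanned by $I\dot\gamma$ is parallel along each geodesic $\gamma$, so
$(\nabla_vI)v=0$. In other words $I$ is nearly K\"ahler. (Nearly K\"ahler structures enter
\cite{CLMS1} in the same way.) A complete simply connected nearly K\"ahler manifold is the
product of a K\"ahler manifold and a strict nearly K\"ahler manifold, and the second
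factor, if present, has positive Ricci curvature \cite{N02}. Since $g_j$ is negatively
curved, $I$ is parallel. This contradicts the assumption on the holonomy.

It follows that every $g$ near $g_0$ with holonomy $SO(n)$ has an ergodic frame flow. Each
non-zero eigenspace of this flow is then one-dimensional. The simple group $K$ acts
trivially on it, so the eigenfunctions descend to $SM$, where they are constant. The flow
is thus weakly mixing, and it is Bernoulli by \cite{Ra74,Ru78} as before. The metrics with
smaller holonomy are covered by Theorem \ref{main}. \qed

\section*{Appendix}

Our convention is $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$, so that $R(e,Je)=-J$ for a
unit vector $e$ on the unit two-sphere. The curvature is a symmetric endomorphism of
$\Lambda^2\R^n=\mathfrak{so}(n)$ with values in $\mathfrak g$. Hence $R(\xi,\eta)$ depends
only on the orthogonal projection of $\xi\wedge\eta$ to $\mathfrak g_\C$.

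In the quaternion-K\"ahler case the curvature acts on $\mathfrak{sp}(1)$ as a scalar, which
is proportional to the scalar curvature $s$. See \cite{Sa82} and \cite[Chapter 14]{Besse}.
For $m=1$ this is the definition adopted in \S\ref{twistor}.

If $\xi,\eta\in L$, then $\xi\wedge\eta$ is an eigenvector of $iJ$ with eigenvalue $2$. The
corresponding eigenspace in $\mathfrak g_\C$ is zero in the K\"ahler case, and is $\C E$ in
the quaternionic case. So, respectively,
\begin{equation}\label{curv1}
R(\xi,\eta)=0\qquad\mbox{or}\qquad R(\xi,\eta)\in\C E .
\end{equation}

Let $e_a,Je_a$, $a=1,\dots,n/2$, be an orthonormal basis of $\R^n$, and put
$\ve_a=(e_a+iJe_a)/\sqrt2\in L$. The bivector $\sum e_a\wedge Je_a$ is proportional to $J$.
If $M$ is Einstein, then
\[
\sum_aR(e_a,Je_a)=-\kappa J,
\]
where $\kappa=s/n$ in the K\"ahler case and $\kappa=s/(n+8)$ in the quaternionic case. Since
$R(\ve_a,\bar\ve_a)=-iR(e_a,Je_a)$, the structure equations (\ref{structure}) give
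\begin{equation}\label{curv2}
\sum_a[B(\ve_a),B(\bar\ve_a)]=-\kappa\,iJ^* .
\end{equation}

\begin{thebibliography}{99}

\bibitem{Besse} A. L. Besse, {\em Einstein Manifolds}, Springer, 1987.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models
for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem{Bo46} S. Bochner, Vector fields and Ricci curvature, Bull. Amer. Math. Soc.
{\bf 52} (1946).

\bibitem{B75} M. Brin, The topology of group extensions of $C$-systems, Mat. Zametki
{\bf 18} (1975).

\bibitem{B82} M. Brin, Ergodic theory of frame flows, in {\em Ergodic Theory and Dynamical
Systems II}, Progr. Math. {\bf 21}, Birkh\"auser, 1982.

\bibitem{BG80} M. Brin and M. Gromov, On the ergodicity of frame flows, Invent. Math.
{\bf 60} (1980).

\bibitem{BK84} M. Brin and H. Karcher, Frame flows on manifolds with pinched negative
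curvature, Compositio Math. {\bf 52} (1984).

\bibitem{BP03} K. Burns and M. Pollicott, Stable ergodicity and frame flows, Geom. Dedicata
{\bf 98} (2003).

\bibitem{CLMS1} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, On the ergodicity of
the frame flow on even-dimensional manifolds, Invent. Math. {\bf 238} (2024).

\bibitem{CLMS2} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, On the ergodicity of
unitary frame flows on K\"ahler manifolds, Ergodic Theory Dynam. Systems {\bf 44} (2024).

\bibitem{DS11} N. S. Dairbekov and V. A. Sharafutdinov, On conformal Killing symmetric tensor
fields on Riemannian manifolds, Siberian Adv. Math. {\bf 21} (2011).

\bibitem{DM03} M. Dunajski and L. J. Mason, Twistor theory of hyper-K\"ahler metrics with
hidden symmetries, J. Math. Phys. {\bf 44} (2003).

\bibitem{DG16} S. Dyatlov and C. Guillarmou, Pollicott--Ruelle resonances for open systems,
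Ann. Henri Poincar\'e {\bf 17} (2016).

\bibitem{DZ16} S. Dyatlov and M. Zworski, Dynamical zeta functions for Anosov flows via
microlocal analysis, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016).

\bibitem{Gu16} H. Guenancia, Semistability of the tangent sheaf of singular varieties,
Algebr. Geom. {\bf 3} (2016).

\bibitem{GPSU} C. Guillarmou, G. P. Paternain, M. Salo and G. Uhlmann, The X-ray transform
for connections in negative curvature, Comm. Math. Phys. {\bf 343} (2016).

\bibitem{GK80} V. Guillemin and D. Kazhdan, Some inverse spectral results for negatively
curved 2-manifolds, Topology {\bf 19} (1980).

\bibitem{HMS16} K. Heil, A. Moroianu and U. Semmelmann, Killing and conformal Killing
tensors, J. Geom. Phys. {\bf 106} (2016).

\bibitem{Ko80} S. Kobayashi, The first Chern class and holomorphic tensor fields, Nagoya
Math. J. {\bf 77} (1980).

\bibitem{K83} V. N. Kolokoltsov, Geodesic flows on two-dimensional manifolds with an
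additional first integral that is polynomial in the velocities, Math. USSR-Izv. {\bf 21}
(1983).

\bibitem{L23} T. Lefeuvre, Isometric extensions of Anosov flows via microlocal analysis,
Comm. Math. Phys. {\bf 399} (2023).

\bibitem{MZ42} D. Montgomery and L. Zippin, A theorem on Lie groups, Bull. Amer. Math. Soc.
{\bf 48} (1942).

\bibitem{Mo66} C. C. Moore, Ergodicity of flows on homogeneous spaces, Amer. J. Math.
{\bf 88} (1966).

\bibitem{N02} P.-A. Nagy, On nearly-K\"ahler geometry, Ann. Global Anal. Geom. {\bf 22}
(2002).

\bibitem{Ra74} M. Ratner, Anosov flows with Gibbs measures are also Bernoullian, Israel J.
Math. {\bf 17} (1974).

\bibitem{Ru78} D. J. Rudolph, Classifying the isometric extensions of a Bernoulli shift,
J. Analyse Math. {\bf 34} (1978).

\bibitem{Sa82} S. Salamon, Quaternionic K\"ahler manifolds, Invent. Math. {\bf 67} (1982).

\bibitem{SW02} U. Semmelmann and G. Weingart, Vanishing theorems for quaternionic K\"ahler
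manifolds, J. Reine Angew. Math. {\bf 544} (2002).

\bibitem{ST22} M. Stover and D. Toledo, Residual finiteness for central extensions of
arithmetic lattices in $PU(n,1)$, Michigan Math. J. {\bf 72} (2022).

\end{thebibliography}
\end{document}
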